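\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The asymptotic cones of flying wings in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\ge3$, we determine the asymptotic cones of $n$-dimensional $O(2)$-symmetric flying wing steady Ricci solitons with positive curvature operator. They are exactly the convex cones in $\R^{n-1}$ that contain no line and are circumscribed about a ball. For $n\ge4$ these cones form an infinite-dimensional family, and each non-simplicial one is attained by infinitely many solitons.
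\end{abstract}

\maketitle

\section{Introduction}

A complete Riemannian manifold $(M^n,g)$ is a steady gradient Ricci soliton if
\begin{equation}
\Ric=\nabla^2f
\end{equation}
for a smooth function $f$. If $\phi_t$ is the flow of $\nabla f$, then $\phi_{-t}^*g$ is an eternal Ricci flow, and such flows model Type II singularities. A soliton with non-negative curvature has a unique asymptotic cone, and a basic question is which cones occur.

Hamilton's cigar \cite{cigar} and the Bryant soliton \cite{Bry} are asymptotic to rays. Hamilton predicted that in dimension three there are also solitons asymptotic to sectors, the flying wings. Lai constructed them in \cite{Lai1}, proved that all 3D steady gradient solitons are $O(2)$-symmetric in \cite{Lai2}, and realized every sector of angle in $(0,\pi)$ in \cite{Lai3}. In higher dimensions, solitons with non-negative curvature operator were obtained as limits of expanding solitons by Lai \cite{Lai1}, Lavoyer--Peachey \cite{LP} and Chan--Lai--Lee \cite{CLL}. The largest of these families has $n-2$ parameters, given by the Ricci eigenvalues at a critical point of $f$. To our knowledge, the only prescribed cones in higher dimensions are those of the $O(n-2)\times O(2)$-symmetric extension indicated in \cite{Lai3}.

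In this paper, a \emph{flying wing} is an $O(2)$-symmetric steady gradient Ricci soliton $(M^n,g,f)$, $n\ge3$, with positive curvature operator, whose orbit space has an asymptotic cone of the largest possible dimension $n-1$; see Definition \ref{d:sym}. For $n=3$ this is the usual notion, by \cite{Lai2}. We call a convex cone in $\R^{n-1}$ \emph{circumscribed} if it contains no line and has the form
\[
\CC_\Sigma=\{x:\ip{\nu}{x}\ge0\text{ for all }\nu\in\Sigma\},
\]
where $\Sigma$ is a closed set of unit vectors with $\ip{\nu}{V}=2$ for all $\nu\in\Sigma$ and some $V\in\R^{n-1}$. In other words, all the faces touch the ball of radius $2$ around $V$. Our first two theorems show that these are exactly the asymptotic cones of flying wings.

\begin{theorem}[Existence]\label{t:exist}
For any $n\ge3$ and any circumscribed cone $\CC\subset\R^{n-1}$, there is a flying wing on $\R^n$ whose asymptotic cone is $\CC$.
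\end{theorem}

\begin{theorem}[Obstruction]\label{t:obstr}
The asymptotic cone of any $n$-dimensional flying wing is isometric to a circumscribed cone in $\R^{n-1}$. In particular, it is flat.
\end{theorem}

Every sector of angle less than $\pi$ is circumscribed, so for $n=3$ we get a new proof of the existence theorem of \cite{Lai3}. For $n\ge4$, the set $\Sigma$ may be any closed subset of a small $(n-3)$-sphere that spans $\R^{n-1}$. Hence steady solitons with positive curvature operator come in infinite-dimensional families. In dimension four, for example, $\Sigma$ can be a circle, any finite subset of it with at least three points, or a Cantor set. On the other hand, non-round elliptic cones never occur.

It is asked in \cite{Lai3} whether a 3D flying wing is determined by its cone. Our third theorem shows that the corresponding statement fails in every higher dimension. We call $\CC_\Sigma$ \emph{simplicial} if $\Sigma$ has exactly $n-1$ points.

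\begin{theorem}[Non-uniqueness]\label{t:nonuniq}
Every circumscribed cone that is not simplicial is the asymptotic cone of infinitely many flying wings, no two of which are isometric up to scaling.
\end{theorem}

We do not address uniqueness for simplicial cones, or cones of dimension less than $n-1$. The $O(2)$-symmetry is a hypothesis in Theorem \ref{t:obstr}.

In mean curvature flow, circumscribed convex sets were shown to govern ancient solutions and translators in slabs by Bourni--Langford--Tinaglia \cite{BLT}. Compact $O(2)\times O(n-1)$-symmetric ancient Ricci flows with bounded circle orbits were constructed in \cite{BBLL}. The function \eqref{e:F} below is borrowed from the study of travelling fronts, see Monneau--Roquejoffre--Roussier-Michon \cite{MRR}.

The idea behind the proofs is as follows. A flying wing looks like $\CC\times S^1$, closed up by a cigar along each face. If the circle has length $2\pi$, then each face moves inward with speed $2$. So the cone moves by a translation exactly when it is circumscribed. To construct the soliton, we flow a capped-off product of a large convex body with $S^1$. The difficulty is to locate the faces up to an error that does not grow with time, although the Ricci flow has no comparison principle. We obtain a scalar comparison principle by evolving the Euclidean coordinates by the heat equation. It rests on a sharp gradient estimate (Lemma \ref{l:grad}), and shows that the faces do not move too fast. A version of Hamilton's estimate for minimal disks \cite{Ham99} shows that they do not move too slowly. The two bounds pass to eternal limits, and the Harnack inequality produces a soliton among these. The proof of Theorem \ref{t:obstr} starts from the distance distortion argument of \cite{Lai3}.

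\section{Preliminaries}

We write $m=n-1$ and $\square=\partial_t-\Delta$.

\begin{defn}\label{d:sym}
A complete manifold $(M^n,g)$ is \emph{$O(2)$-symmetric} if $O(2)$ acts by isometries, the fixed set $\Gamma$ of $SO(2)$ is a non-empty submanifold of codimension two, and $M\setminus\Gamma$ is equivariantly isometric to a warped product $(N^\circ\times S^1,g_N+\varphi^2d\theta^2)$, $\theta\in\R/2\pi\mathbb Z$.
\end{defn}

The orbit space $N=N^\circ\cup\Gamma$ has totally geodesic boundary $\Gamma$, on which $\varphi=0$ and $|\nabla\varphi|=1$. Its double $\bar N$ is the fixed set of a reflection, so it is a complete totally geodesic hypersurface of $M$. We regard invariant functions as functions on $N$, write $d$ for the distance in $N$, and set $\rho=d(\cdot,\Gamma)$ and $e_\theta=\varphi^{-1}\partial_\theta$. For $X\in TN^\circ$ and an invariant function $v$,
\begin{equation}\label{e:warp}
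\Rm(e_\theta\wedge X)=-\varphi^{-1}e_\theta\wedge\nabla_X\nabla\varphi,\qquad \nabla^2v(e_\theta,e_\theta)=\ip{\nabla\log\varphi}{\nabla v}.
\end{equation}
Under the Ricci flow, $\square\log\varphi=0$ on $M\setminus\Gamma$.

Suppose $\Rm\ge0$. Then $\varphi$ is concave on $N$ by \eqref{e:warp}, and $\rho$ is concave by \cite[Theorem 1.10]{CG}. A geodesic through $x\in N^\circ$ extends by $\rho(x)$ in both directions. Hence
\begin{equation}\label{e:conc}
|\varphi(y)-\varphi(x)|\le\frac{d(x,y)}{\rho(x)}\,\varphi(x)\quad\text{for all }y\in N,\qquad |\nabla\varphi|\le\frac\varphi\rho .
\end{equation}

We use the following known results.

\begin{lem}[Curvature estimates]\label{l:curv}
Let $g(t)$, $t_0\le t\le t_1$, be a possibly incomplete Ricci flow with $\Rm\ge0$, and suppose that $B_{t_1}(x,r)$ is relatively compact.
\begin{enumerate}
\item \cite[Corollary 11.6]{Per} If $\vol B_t(x,r)\ge wr^n$ for all $t$, then we have $R\le C(n,w)(r^{-2}+(t-t_0)^{-1})$ on $B_t(x,r/4)$.
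\item \cite[Corollary 11.6]{Per} If the flow is ancient and $\vol B_{t_1}(x,r)\ge wr^n$, then $R\le C(n,w)r^{-2}$ on $B_{t_1}(x,r/4)$.
\item \cite[Theorem 3.1]{Chen} If $B_{t_0}(x,r)$ is flat and $R\le K/(t-t_0)$ on $B_t(x,r)$ for all $t$, then $R\le C(n,K)r^{-2}$ on $B_t(x,r/2)$.
\end{enumerate}
\end{lem}

\begin{lem}[Harnack estimates]\label{l:harnack}
Let $g(t)$ be a complete Ricci flow with bounded curvature and $\Rm\ge0$.
\begin{enumerate}
\item \cite{HamHarnack} If it is ancient, then $R(y,t)\ge R(x,s)\exp\big(-\frac{d_s^2(x,y)}{2(t-s)}\big)$ for $s<t$.
\item \cite{HamEternal} If it is eternal and simply connected, $\Rm>0$, and $R$ attains its supremum over space-time, then it is a steady gradient soliton.
\item \cite[(7.16)]{Per} If it is defined on $[-T,T]$, then the reduced distance $l$ based at a point at time $T$ satisfies $|\nabla l|^2+R\le C(n)\,l/\tau$ at time $T-\tau$, for $\tau\le3T/2$.
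\end{enumerate}
\end{lem}

We also use the theorem of Gromoll and Meyer (see \cite{CE}): a complete non-compact manifold with sectional curvature in $(0,K]$ is diffeomorphic to $\R^n$ and has injectivity radius at least $\pi/\sqrt K$.

\section{Ricci flows out of convex bodies}\label{s:flows}

Fix $V\in\R^m$ with $|V|>2$, and let $S_V=\{\nu\in S^{m-1}:\ip{\nu}{V}=2\}$ and $\beta=\frac1{20}$. In this section and the next, the constants $c,C,D>0$ depend only on $n$ and $|V|$. For a finite measure $\mu$ on $S^{m-1}$, let
\begin{equation}\label{e:F}
F_\mu(x)=-\frac1\beta\log\int e^{-\beta\ip{\nu}{x}}\,d\mu(\nu).
\end{equation}
We call $\mu$ \emph{admissible} if it is purely atomic and its support $\Sigma$ lies in $S_V$ and spans $\R^m$. In this case we also set
\[
A_\mu(x)=\inf_{\nu\text{ an atom}}\Big(\ip{\nu}{x}-\frac1\beta\log\mu(\{\nu\})\Big).
\]
Then $F_\mu\le A_\mu$. Both functions are concave and $1$-Lipschitz, and both increase by $2s$ under the translation by $sV$. As $\lambda\to\infty$, locally uniformly,
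\begin{equation}\label{e:blow}
\lambda^{-1}F_\mu(\lambda x),\ \lambda^{-1}A_\mu(\lambda x)\ \longrightarrow\ \min_{\nu\in\Sigma}\ip{\nu}{x}.
\end{equation}

Fix an admissible $\mu$ and $T\ge1$. In order to work on closed manifolds, we add distant faces. Let $\sigma$ be the uniform probability measure on $S^{m-1}$, let $\kappa$ be large, and put
\[
F=F_{\mu+e^{-\beta\kappa}\sigma},\qquad b(x,t)=F(x)-2t,\qquad \omega=1-|DF|^2 .
\]
Consider the probability measure proportional to the integrand in \eqref{e:F}. Its mean is $DF$, its covariance is $-\beta^{-1}D^2F$, and its third central moment is $\beta^{-2}D^3F$. Since it lives on the unit sphere, its total variance is $\omega\in(0,1]$. Writing $\|\cdot\|$ for the trace norm, we obtain
\begin{equation}\label{e:moments}
\|D^2F\|=\beta\omega,\qquad |D\omega|\le2\beta\omega,\qquad \|D^2\omega\|\le6\beta^2\omega .
\end{equation}

We now define the initial metric. The set $K=\{F\ge-2T\}$ is a smooth compact convex body; let $\mathbf n$ be its outer normal. Fix a smooth concave function $\vartheta:[0,3]\to[0,\frac\pi2]$ with $\vartheta(s)=s$ near $0$ and $\vartheta=\frac\pi2$ on $[2,3]$. Let $\varphi=\sin\vartheta$ and $r(s)=\int_s^3\sqrt{1-\varphi'^2}$. Then
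\[
M=(K\times S^1)\cup\{(q+r(s)\mathbf n(q),z):q\in\partial K,\ s\in[0,3],\ |z|=\varphi(s)\}
\]
is a smooth closed convex hypersurface in $\R^m\times\R^2$. So it is $O(2)$-symmetric with $\Rm\ge0$. Let $g(t)$ be its Ricci flow, starting at time $-T$. Then $\Rm\ge0$ and $\varphi\le1$ for all $t$. We regard $K$ as a fixed subset of $N$, and write $g_E$ for the flat metric on $K\times S^1$.

Choose a smooth function $\eta$ with $\eta(r)=r$ near $0$, $0\le\eta'\le1$, and $\eta'=0$ for $r\ge\frac12$. Let $u:M\to\R^m$ solve $\square u=0$, with initial value $x$ on $K\times S^1$ and $q+\eta(r)\mathbf n(q)$ on the rest of $M$. We write $u_\xi=\ip{u}{\xi}$. Our first lemma is an equality on the cigar, where $\varphi=\tanh s$ and $u=\log\cosh s+2t$.

\begin{lem}[Gradient estimate]\label{l:grad}
At all times, every unit vector $v\in TN$ satisfies
\[
|du(v)|\le1\quad\text{and}\quad\varphi\,|du(v)|+|d\varphi(v)|\le1 .
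\]
\end{lem}

\begin{proof}
We first check the initial time. There $|du(v)|\le1$, because $\partial K$ is convex, $\eta\le r$ and $\eta'\le1$. This also gives the second inequality where $\varphi=1$. Where $\varphi<1$ we have $r>1$, so $du(\partial_s)=0$. Writing $v=v_1+v_2\partial_s$ with $v_1\perp\partial_s$, and using $0\le\vartheta'\le1$, we get
\[
\varphi|du(v)|+|d\varphi(v)|\le|v_1|\sin\vartheta+|v_2|\cos\vartheta\le1.
\]

The first inequality is preserved because $\square|\nabla u_\xi|^2=-2|\nabla^2u_\xi|^2$. The second says that $Q=|\varphi\nabla u_\xi+\nabla\varphi|^2\le1$ for every unit vector $\xi$. The function $Q$ is continuous and equals $1$ on $\Gamma$. Away from $\Gamma$ we have $Q=\varphi^2|\nabla y|^2$, where $y=u_\xi+\log\varphi$ solves $\square y=0$.

Suppose $Q>1$ somewhere. Maximizing $e^{-\delta(t+T)}Q$ up to that time, for a small $\delta>0$, we find a point off $\Gamma$ where $\nabla Q=0$ and $\square\log Q\ge\delta$. At this point let $a=\nabla\log\varphi$ and $e=\nabla y/|\nabla y|$. Then $\nabla\log|\nabla y|=-a$, and so, using also \eqref{e:warp},
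\[
\nabla^2y(e,\cdot)=-|\nabla y|\,a,\qquad \nabla^2y(e_\theta,e_\theta)=|\nabla y|\ip{a}{e}.
\]
Since $\nabla^2y$ is symmetric, these entries give $|\nabla^2y|^2\ge2|a|^2|\nabla y|^2$. Therefore
\[
\square\log Q=\square\log|\nabla y|^2=-2\frac{|\nabla^2y|^2}{|\nabla y|^2}+4|a|^2\le0,
\]
a contradiction.
\end{proof}

The next lemma says that the faces move with speed at most $2$. We abbreviate $b(u,t)$ as $b\circ u$.

\begin{lem}[Inner barrier]\label{l:inner}
At all times, $1-\varphi^2\le e^{-2\,b\circ u}$ and $\rho\ge b\circ u$.
\end{lem}

\begin{proof}
Let
\[
\tilde b=b+\tfrac18\,\omega\,(1-e^{-b}),\qquad \psi=-\tfrac12\log(1-\varphi^2)\in[0,\infty].
\]
The function $\tilde b$ has the same sign as $b$, and $\tilde b\ge b$ where $b\ge0$. We claim that $\psi>\tilde b\circ u$. This gives the first assertion. It also gives $b\circ u<0$ on $\Gamma$, and hence the second assertion, since $b\circ u$ is $1$-Lipschitz.

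The claim holds initially, because $u\notin K$ where $\varphi<1$. Suppose it fails for the first time at some point. There we have $\varphi<1$, $b\ge0$, and
\[
\psi=\tilde b\circ u,\qquad \nabla\psi=\nabla(\tilde b\circ u),\qquad \square(\psi-\tilde b\circ u)\le0.
\]
By \eqref{e:moments} and $|DF|\le1-\frac\omega2$, where $b\ge0$ we have
\begin{align*}
-\partial_t\tilde b&=2+\tfrac14\omega e^{-b},\\
|D\tilde b|&\le(1+\tfrac\omega8)(1-\tfrac\omega2)+\tfrac14\beta\omega\le1-\tfrac\omega4,\\
\|D^2\tilde b\|&\le\tfrac98\beta\omega+\tfrac18\omega e^{-b}+\tfrac12\beta\omega+\tfrac34\beta^2\omega\le\tfrac18\omega e^{-b}+2\beta\omega .
\end{align*}
Since $\square u=0$ and $|du|\le1$, it follows that
\begin{equation}\label{e:boxb}
-\square(\tilde b\circ u)\ge2+\tfrac18\omega e^{-b}-2\beta\omega .
\end{equation}

Next, $\square\varphi^2=-4|\nabla\varphi|^2$ gives $\square\psi=-2P^2$, where $P=|\nabla\varphi|/(1-\varphi^2)$. We claim that at our point
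\begin{equation}\label{e:P}
P\le(1+\tfrac14\varphi^2\omega)^{-1}\le1-\tfrac15\varphi^2\omega .
\end{equation}
This is clear if $\varphi=0$ or $\nabla\varphi=0$. Otherwise let $v=\nabla\varphi/|\nabla\varphi|$. Then
\[
\varphi P=d\psi(v)=\ip{D\tilde b}{du(v)}\le(1-\tfrac\omega4)|du(v)|.
\]
So Lemma \ref{l:grad} gives $1\ge(1+\frac\omega4)\varphi^2P+(1-\varphi^2)P$, which is \eqref{e:P}.

Finally, $P^2\le P$ and $\varphi^2=1-e^{-2\tilde b}\ge1-e^{-b}$. Combining \eqref{e:boxb} and \eqref{e:P}, we get
\[
\square(\psi-\tilde b\circ u)\ge\omega\big(\tfrac25(1-e^{-b})+\tfrac18e^{-b}-2\beta\big)\ge\omega\big(\tfrac18-\tfrac1{10}\big)>0,
\]
a contradiction.
\end{proof}

We now show that the flow hardly moves at a definite depth inside the barrier. For a constant $D\ge4$, let
\[
U_t=\{x\in\R^m:b(x,t)\ge D\}\subset K.
\]
These sets are convex and decrease in $t$.

\begin{lem}[Interior estimate]\label{l:interior}
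There is $D$ such that the following holds if $\kappa$ is large, depending on $\mu$ and $T$. The flow exists on $[-T,T]$, and at every $x\in U_t$ we have
\[
|u(x,t)-x|\le1,\qquad e^{-C/b}g_E\le g(t)\le g_E,\qquad R\le C/b^2 .
\]
\end{lem}

\begin{proof}
In this proof $c$ and $C$ do not depend on $D$. As $\kappa\to\infty$, the functions $\kappa^{-1}F(\kappa x)$ converge to $\min\{\min_\Sigma\ip{\nu}{x},\,1-|x|\}$. So for large $\kappa$ and $|t|\le T$, the set $U_t$ lies in the Euclidean ball of radius $2\kappa$ around $0$, and it contains a ball of radius $\kappa/(4|V|)$. Also $b\le2\kappa$. By convexity,
\begin{equation}\label{e:cone}
|U_t\cap B^{\R^m}(x,r)|\ge c\,r^m\quad\text{for }x\in U_t,\ r\le b(x,t).
\end{equation}

Let $t_1\le T$ be maximal such that, for $t<t_1$, the flow exists and satisfies
\begin{equation}\label{e:boot}
|u-x|\le1\quad\text{and}\quad g(t)\ge\tfrac14g_E\quad\text{on }U_t.
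\end{equation}
We always have $g(t)\le g_E$. Take $t<t_1$ and $x\in U_t$, and let $L=b(x,t)$. By Lemma \ref{l:inner}, $\rho(x)\ge L-1\ge\frac34L$ at time $t$, and hence at all times $t'\le t$. So in the cover $N^\circ\times\R$ of $M\setminus\Gamma$, the $g(t')$-ball of radius $L/2$ around a lift of $x$ is relatively compact. It contains
\[
\big(U_t\cap B^{\R^m}(x,L/4)\big)\times(-L/4,L/4),
\]
so its volume is at least $cL^n$ by \eqref{e:cone} and \eqref{e:boot}. Lemma \ref{l:curv}(1) gives $R\le C(L^{-2}+(t'+T)^{-1})$ on $B_{t'}(x,L/8)$. The ball $B_{-T}(x,L)$ is flat, so we can apply Lemma \ref{l:curv}(3) for $t'+T\le L^2$. We conclude that
\begin{equation}\label{e:RL}
R\le C/L^2\quad\text{on }B_{t'}(x,L/16),\text{ for all }t'\le t.
\end{equation}
At a fixed point, $b$ decreases at rate $2$. Integrating $R\le C/b^2$ in time therefore gives $g(t)\ge e^{-C/b}g_E$ on $U_t$.

Next we estimate $u$. For a unit vector $\xi$, the Hessian $\nabla^2u_\xi$ solves the Lichnerowicz heat equation, and it vanishes initially over $K$. On the balls in \eqref{e:RL}, the function $G=(8+|\nabla u_\xi|^2)|\nabla^2u_\xi|^2$ satisfies $\square G\le-cG^2+CL^{-4}$. The usual cutoff argument for Shi's estimates then gives $|\nabla^2u_\xi|(x,t)\le C/L\le C/D$. For large $D$, on the region $\bigcup_tU_t\times\{t\}$ we have
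\[
\square|\nabla^2u_\xi|\le CR\,|\nabla^2u_\xi|\le\tfrac12|\nabla^2u_\xi|,\qquad
\square e^{-b\circ u}\ge(2-\beta-1)e^{-b\circ u}\ge\tfrac12e^{-b\circ u}.
\]
The parabolic boundary of this region lies in $\{b=D\}\cup\{t=-T\}$, and $|b\circ u-b|\le1$. So the maximum principle gives $|\nabla^2u_\xi|\le CD^{-1}e^{D-b}$. Integrating $\partial_tu=\Delta u$ in time, we obtain $|u-x|\le C/D$ on $U_t$.

If $D$ is large, both inequalities in \eqref{e:boot} are thus strictly improved. Moreover, for $t<t_1$ the volume of $M$ stays bounded below by \eqref{e:boot}, and its diameter does not increase. By Lemma \ref{l:curv}(1), the flow extends past $t_1$. Hence $t_1=T$.
\end{proof}

Since $u$ is $1$-Lipschitz and $U_t$ is convex, it follows that
\begin{equation}\label{e:dist}
|x-x'|-2\le d_t(x,x')\le|x-x'|\quad\text{for }x,x'\in U_t .
\end{equation}
The next lemma says that the faces move with speed at least $2$.

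\begin{lem}[Outer barrier]\label{l:outer}
For $x\in U_t$ we have $\rho(x,t)\le4(A_\mu(x)-2t)+C$.
\end{lem}

\begin{proof}
For $\epsilon>0$, let $S_\epsilon(t)$ be the infimum of $\int(\varphi+\epsilon)\,ds$ over curves in $(N,g(t))$ from $\Gamma$ to $x$. A minimizer $\gamma$, parametrized by $g(t)$-arclength, is orthogonal to $\Gamma$. It satisfies $\nabla_{\gamma'}\gamma'=(\nabla\log(\varphi+\epsilon))^\perp$, so $\nabla^2\varphi(\gamma',\gamma')\le(\varphi\circ\gamma)''$. Both $\Ric(\gamma',\gamma')$ and $\Ric(e_\theta,e_\theta)$ are at least the sectional curvature $-\nabla^2\varphi(\gamma',\gamma')/\varphi$. Keeping $\gamma$ fixed, we bound the upper right derivative of $S_\epsilon$ by
\[
\frac{d^+}{dt}S_\epsilon\le-\int_\gamma\varphi\big(\Ric(\gamma',\gamma')+\Ric(e_\theta,e_\theta)\big)\le2\int(\varphi\circ\gamma)''\le2|\nabla\varphi|(x)-2 .
\]

By Lemmas \ref{l:inner} and \ref{l:interior}, $1-\varphi\le e^{4-2b(x,t)}$ on the unit ball around $x$. By concavity the same bound holds for $|\nabla\varphi|(x)$. So the time integral of $|\nabla\varphi|(x)$ is at most $C$.

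Since $F\le A_\mu$, the body $K$ lies in each of the half-spaces that define $\{A_\mu\ge-2T\}$. Hence the distance from $x$ to $\partial K$ is at most $A_\mu(x)+2T$, and $S_\epsilon(-T)\le(1+\epsilon)(A_\mu(x)+2T+3)$. Therefore
\[
\limsup_{\epsilon\to0}S_\epsilon(t)\le A_\mu(x)-2t+C.
\]
On the other hand, \eqref{e:conc} gives $S_\epsilon(t)\ge\frac12\varphi(x)\rho(x)\ge\frac14\rho(x)$.
\end{proof}

Finally, choose $x_0$ with $F_\mu(x_0)\ge D+1$, and let $o_t=x_0+tV$. If $\kappa$ is large, then $o_t\in U_t$ for all $|t|\le T$.

\begin{lem}\label{l:bounded}
For $|t|\le T/2$ we have $R\le C$ on $B_t(o_t,T)$.
\end{lem}

\begin{proof}
Let $l$ be the reduced distance based at a point of the orbit $o_T$ at time $T$. By Lemma \ref{l:interior}, $R(o_T,T-\tau)\le C(D+2\tau)^{-2}$. Testing with the constant curve gives $l\le C$ at this point at all times.

For $|t|\le T/2$ we have $\tau=T-t\in[T/2,3T/2]$, and $d_t(o_T,o_t)\le2|V|T$ by \eqref{e:dist}. By Lemma \ref{l:harnack}(3), $\sqrt l$ is $CT^{-1/2}$-Lipschitz. So on $B_t(o_t,T)$ we have $l\le CT$, and thus $R\le Cl/\tau\le C$.
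\end{proof}

\section{Eternal limits}

In this section we let $T\to\infty$ and find a soliton among the limits. From now on $b=F_\mu-2t$ and $U_t=\{b\ge D\}$, and the constants $C,D$ are those found in Section \ref{s:flows}.

\begin{defn}\label{d:wing}
Let $\mu$ be admissible. A \emph{$\mu$-wing} is a complete, eternal, $O(2)$-symmetric Ricci flow with $\Rm\ge0$, $R\le C$ and $\varphi\le1$, together with an open embedding $\R^m\subset N^\circ$, such that for all $t\in\R$ and $x,x'\in U_t$:
\begin{enumerate}
\item[(W1)] $e^{-C/b}g_E\le g(t)\le g_E$ and $R\le C/b^2$ at $x$;
\item[(W2)] $|x-x'|-2\le d_t(x,x')\le|x-x'|$;
\item[(W3)] $b(x,t)-1\le\rho(x,t)\le4(A_\mu(x)-2t)+C$.
\end{enumerate}
\end{defn}

If $g(t)$ is a $\mu$-wing, then so is $g(t+s)$, with the embedding $x\mapsto x+sV$. We call this the \emph{shift} by $s$.

\begin{lem}[Compactness]\label{l:compact}
For every admissible $\mu$ there is a $\mu$-wing. Moreover, let $\mu'$ be a finite atomic measure on $S_V$, possibly zero. Then any sequence of $(\mu+\frac1k\mu')$-wings subconverges smoothly to a $\mu$-wing.
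\end{lem}

\begin{proof}
For the first assertion, take the flows of Section \ref{s:flows} with $T\to\infty$ and $\kappa\to\infty$ fast enough. In both assertions we base the flows at a point $x_0$ deep inside $U_0$. The curvature is uniformly bounded, on larger and larger regions, by Lemma \ref{l:bounded} or by definition. The flows are non-collapsed at $x_0$ by (W1). So Hamilton's compactness theorem \cite{HamCpt} gives a complete eternal limit.

The $O(2)$-actions subconverge because the orbits have length at most $2\pi$. The fixed sets stay at bounded distance from $x_0$ by (W3), and they converge as totally geodesic submanifolds. By \eqref{e:conc}, $\varphi$ is locally bounded below away from them, and two points of an orbit that differ by an angle $\theta\in[0,\pi]$ have distance at least $\frac12\min\{\rho,\varphi\theta\}$. So the limit is $O(2)$-symmetric in the sense of Definition \ref{d:sym}.

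Every compact subset of $\R^m$ lies deep inside $U_t$ when $t$ is very negative. By (W1) and Shi's estimates, the embeddings therefore subconverge smoothly to an embedding of $\R^m$. The bounds of Section \ref{s:flows}, respectively (W1)--(W3), pass to the limit. In the second assertion we use that $F_{\mu+\mu'/k}\to F_\mu$ and $A_{\mu+\mu'/k}\le A_\mu$.
\end{proof}

\begin{lem}[Large scale geometry]\label{l:GH}
Let $(M_k,g_k(t))$ be $\mu_k$-wings and let $\lambda_k\to\infty$. Suppose that $\lambda_k^{-1}F_{\mu_k}(\lambda_kx)$ and $\lambda_k^{-1}A_{\mu_k}(\lambda_kx)$ converge locally uniformly to the same function $H$. Then, after rescaling by $\lambda_k^{-1}$, the inclusions $U_0\subset(N_k,g_k(0))$ are pointed Gromov--Hausdorff approximations, and both $N_k$ and $M_k$ converge to $\{H\ge0\}\subset\R^m$.

In particular, the asymptotic cone of a $\mu$-wing, and of its orbit space, is $\CC_\Sigma$ with $\Sigma=\operatorname{supp}\mu$.
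\end{lem}

\begin{proof}
The function $H$ is concave and $H(x+sV)=H(x)+2s$. So the convex sets $\lambda_k^{-1}U_0$ converge to $\{H\ge0\}$. By (W2), the inclusions distort distances by at most $2$. It remains to show that their images become dense.

Fix $x$ with $H(x)>0$, and let $x_k=\lambda_kx$. By (W3), $\rho(x_k)\ge\frac12H(x)\lambda_k$ for large $k$. Let $p_k\in N_k\setminus U_0$ with $d(x_k,p_k)=O(\lambda_k)$. A minimizing geodesic from $x_k$ to $p_k$ leaves $U_0$ at a point $x_k'$ with $F_{\mu_k}(x_k')=D$, and $|x_k'|=O(\lambda_k)$ by (W2). So $A_{\mu_k}(x_k')=o(\lambda_k)$, and $\rho(x_k')=o(\lambda_k)$ by (W3). Since $\rho$ is concave and non-negative,
\[
d(x_k',p_k)\le\frac{\rho(x_k')}{\rho(x_k)}\,d(x_k,p_k)=o(\lambda_k).
\]
This proves the claim for $N_k$. It follows for $M_k$ because $\varphi\le1$. The last assertion follows from \eqref{e:blow}.
\end{proof}

\begin{lem}\label{l:positive}
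Every $\mu$-wing has $\Rm>0$, and hence is diffeomorphic to $\R^n$.
\end{lem}

\begin{proof}
By Hamilton's strong maximum principle \cite{Ham86}, for a dense set of times the image $\mathfrak h$ of $\Rm$ is a parallel bundle of Lie subalgebras of $\Lambda^2TM$. Since $\Rm>0$ is preserved, it suffices to prove it at these times. After a shift, assume that $t=0$ is one of them.

The slices $N^\circ\times\{\theta\}$ are totally geodesic and $e_\theta$ is parallel along them. So
\[
E=\{X\in TN^\circ:e_\theta\wedge X\in\mathfrak h\}
\]
is a parallel subbundle. By \eqref{e:warp} it contains the range of $\nabla^2\varphi$. If $E=TN^\circ$ we are done, because $e_\theta\wedge TN^\circ$ generates $\mathfrak{so}(n)$.

Suppose $E^\perp\ne0$. The $E^\perp$-component of $\nabla\varphi$ is parallel. It vanishes, because $|\nabla\varphi|\le1/\rho$ and $\rho$ is unbounded. So $\varphi$ is constant along every geodesic tangent to $E^\perp$. Such a geodesic is therefore complete in $N^\circ$, and the positive concave function $\rho$ is constant along it.

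Let $\gamma_\lambda$ be such a geodesic through $\lambda V$. For large $\lambda$ we have $\rho\ge\lambda$ along it. By Lemma \ref{l:GH} and (W3), the rescaled curves subconverge to a curve $\R\to\CC_\Sigma$ that stays a definite distance from $\partial\CC_\Sigma$. On compact subsets of the interior of $\CC_\Sigma$, (W1) shows that $\lambda^{-2}g_N$ converges in $C^0$ to the Euclidean metric, with bounded curvature. So the injectivity radius there is bounded below \cite{CGT}. The limit curve is thus locally minimizing with unit speed, that is, a straight line. But $\CC_\Sigma$ contains no line, since $\Sigma$ spans $\R^m$.
\end{proof}

The following is the main result of this section.

\begin{prop}\label{p:soliton}
For every admissible $\mu$, there is a $\mu$-wing whose time-zero slice is a steady gradient Ricci soliton.
\end{prop}

\begin{proof}
\textbf{Case 1:} $V$ lies in the interior of the convex cone spanned by $\Sigma=\operatorname{supp}\mu$. Then there is $\delta>0$ with $\ip{V}{y}\ge\delta|y|$ for all $y\in\CC_\Sigma$. Take any $\mu$-wing and any $p\in N$. Let $o_t=x_0+tV\in U_t$ and $w(t)=d_t(p,o_t)$. We claim that $\liminf_{t\to\infty}w(t)<\infty$.

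Suppose $w(s)=\lambda$ is large. Lemma \ref{l:GH} applies to any sequence of shifts, so it holds uniformly in $s$. Hence at time $s$ the point $p$ is within $o(\lambda)$ of a point of $U_s$ of the form $sV+\lambda y+o(\lambda)$, where $y\in\CC_\Sigma$ and $|y|=1$. Let $\tau=\delta\lambda/|V|^2$. Distances do not increase in time, so (W2) gives
\[
w(s+\tau)\le d_s(p,o_{s+\tau})\le\lambda\Big|y-\frac{\delta V}{|V|^2}\Big|+o(\lambda)\le\lambda\Big(1-\frac{\delta^2}{|V|^2}\Big)^{1/2}+o(\lambda).
\]
So whenever $w$ exceeds a fixed constant, it drops by a definite factor at a later time. This proves the claim.

Choose $t_k\to\infty$ with $w(t_k)$ bounded. By Lemma \ref{l:harnack}(1), $R(p,t)$ increases to the supremum of $R$ over space-time. By Lemma \ref{l:compact}, the shifts by $t_k$ subconverge to a $\mu$-wing. The point $p$ has a limit in it, at which $R$ attains its space-time supremum. By Lemmas \ref{l:positive} and \ref{l:harnack}(2), this $\mu$-wing is a steady gradient soliton.

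Since $\nabla R=-2\Ric(\nabla f)$ and $\Ric>0$, the maximum point of $R$ is a critical point of $f$. As $R+|\nabla f|^2$ is constant, we get
\begin{equation}\label{e:gradf}
|\nabla f|^2\le\sup R\le C.
\end{equation}

\textbf{Case 2:} $\mu$ is arbitrary. Let $\mu'$ be the counting measure on the vertices of a regular simplex inscribed in $S_V$. Then $\mu+\frac1k\mu'$ is as in Case 1, which gives solitons $(M_k,g_k,f_k)$. By Lemma \ref{l:compact}, they subconverge to a $\mu$-wing. The constant in \eqref{e:gradf} does not depend on $k$, and $\nabla^2f_k=\Ric_{g_k}$. So, after adding constants, the $f_k$ subconverge smoothly to a potential function on the limit.
\end{proof}

\section{Proof of main results}

\begin{proof}[Proof of Theorem \ref{t:exist}]
Let $\CC=\CC_\Sigma$ with $\Sigma\subset S_V$. Since $\CC$ contains no line, $\Sigma$ spans $\R^m$, and so $|V|>2$. Choose a finite atomic measure $\mu$ whose atoms are dense in $\Sigma$. Proposition \ref{p:soliton} gives an $O(2)$-symmetric steady gradient soliton. By Lemma \ref{l:positive}, it has positive curvature operator and is diffeomorphic to $\R^n$. By Lemma \ref{l:GH}, the soliton and its orbit space are both asymptotic to $\CC$.
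\end{proof}

\begin{proof}[Proof of Theorem \ref{t:obstr}]
Let $(M,g,f)$ be a flying wing. After averaging, $f$ is $O(2)$-invariant, so $\nabla f$ is tangent to $\Gamma$. Both $R$ and $|\nabla f|$ are bounded, since $R+|\nabla f|^2$ is constant. In this proof, constants may depend on the soliton.

Let $X$ be the asymptotic cone of $N$. It has dimension $m$, so by volume convergence \cite{BGP} and volume comparison, every $r$-ball in $N$ has volume at least $cr^m$. Fix $\lambda_k\to\infty$ such that $\rho/\lambda_k$ and $f/\lambda_k$ converge to functions $\rho_\infty$ and $f_\infty$ on $X$. The function $\rho_\infty$ is concave. It is not identically zero, for otherwise $N$ and $\bar N$ would have the same asymptotic cone, although $\bar N$ has twice the volume. So $X^\circ=\{\rho_\infty>0\}$ is convex and dense in $X$.

\textbf{Step 1:} \emph{After a rescaling, $\varphi\to1$ uniformly as $\rho\to\infty$.} This step follows Lemmas 2.4 and 3.5 and Proposition 3.7 of \cite{Lai3}.

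By \eqref{e:conc}, the ball of radius $\rho(x)/2$ around a lift of $x$ in $N^\circ\times\R$ has volume at least $c\rho(x)^n$. So Lemma \ref{l:curv}(2) gives
\begin{equation}\label{e:quad}
R\le C/\rho^2 .
\end{equation}
Write $x_\tau=\phi_\tau(x)$, and let $\gamma$ be a minimizing geodesic from $\Gamma$ to $x_\tau$. By \eqref{e:conc} we have $\varphi\le2\varphi(x_\tau)$ on $\gamma$. So for almost every $\tau$,
\begin{equation}\label{e:ODE}
\begin{aligned}
\frac{d}{d\tau}\rho(x_\tau)&=\int_\gamma\Ric(\gamma',\gamma')\ge\int_\gamma\frac{-\varphi''}{\varphi}\ge\frac{1-\varphi/\rho}{2\varphi}(x_\tau),\\
0\le\frac{d}{d\tau}\log\varphi(x_\tau)&=\Ric(e_\theta,e_\theta)\le\frac{C}{\rho(x_\tau)^2}.
\end{aligned}
\end{equation}
Suppose $\varphi(x)\le\epsilon\rho(x)$ for a small $\epsilon$. As long as $\varphi(x_\tau)\le2\varphi(x)$, these inequalities give
\begin{equation}\label{e:growth}
\rho(x_\tau)\ge\rho(x)+\frac{\tau}{8\varphi(x)},\qquad \log\frac{\varphi(x_\tau)}{\varphi(x)}\le8C\frac{\varphi(x)}{\rho(x)}.
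\end{equation}
If $8C\epsilon<\log2$, then \eqref{e:growth} holds for all $\tau\ge0$.

Such a point $x$ exists. Otherwise $\varphi\ge\epsilon\rho$ everywhere, and since $\rho_\infty\not\equiv0$, the manifold $M$ would have Euclidean volume growth. This is impossible for a non-flat ancient flow with bounded non-negative curvature operator \cite[11.4]{Per}. Now apply \eqref{e:conc} at $x_\tau$ and let $\tau\to\infty$. Since $d(x_\tau,y)\le C\tau+d(x,y)$, we see that $\varphi$ is bounded.

Hence \eqref{e:growth} holds at every point $x$ where $\rho$ is large, and $\varphi(x_\tau)$ increases to a limit $h(x)\le\varphi(x)e^{C/\rho(x)}$. For two such points, Perelman's distance distortion estimate \cite[8.3(b)]{Per} and \eqref{e:quad} give
\begin{equation}\label{e:distort}
0\le\frac{d}{d\tau}d(x_\tau,x'_\tau)\le\frac{C}{\min\{\rho(x_\tau),\rho(x'_\tau)\}}.
\end{equation}
So $d(x_\tau,x'_\tau)=O(\log\tau)$, and $h(x)=h(x')$ by \eqref{e:conc}. We rescale so that $h=1$, which completes the step. Since $\varphi$ is bounded, $X$ is also the asymptotic cone of $M$.

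\textbf{Step 2:} \emph{$X$ is a convex cone in $\R^m$, and $f_\infty=\ip{V}{\cdot}$ for some $V$.} Take finitely many points of $X^\circ$, and approximate them by points of $N$ with $\rho\ge c\lambda_k$. Apply $\phi_{s\lambda_k}$, for a fixed large $s$. By \eqref{e:distort}, their mutual distances change by a bounded amount as $k\to\infty$. By \eqref{e:growth}, their images satisfy $\rho\ge cs\lambda_k$.

By \eqref{e:quad}, the volume bound and \cite{CGT}, near these images $\lambda_k^{-2}g_N$ has curvature at most $Cs^{-2}$ and injectivity radius at least $cs$. Letting $k\to\infty$ and then $s\to\infty$, we find that every finite subset of $X^\circ$ embeds isometrically in $\R^m$. Hence so does $X$. Its image is a closed convex cone with non-empty interior, and we put the apex at $0$.

Geodesics can be extended through any point of $X^\circ$, by the same injectivity radius bound, so $X^\circ$ lies in the interior of $X$. The converse inclusion follows from the concavity of $\rho_\infty$. Thus $\rho_\infty$ is the distance to $\partial X$. By \eqref{e:quad} we have $|\nabla^2f|\le C/\rho^2$, so $f_\infty$ is affine on $X^\circ$. It vanishes at $0$, so $f_\infty=\ip{V}{\cdot}$.

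\textbf{Step 3:} \emph{$X$ is circumscribed.} Let $x\in X^\circ$ have a unique nearest point $q\in\partial X$, and let $\nu=(x-q)/|x-q|$. The tangent cone of $X$ at $q$ is the half-space with inner normal $\nu$. Choose $x_k\in N$ converging to $x$, and minimizing geodesics $\gamma_k$ from points $q_k\in\Gamma$ to $x_k$ that realize $\rho(x_k)$. Then $q_k$ converges to $q$.

By volume convergence and volume comparison, at any fixed scale the volume ratios of $\bar N$ at $q_k$ tend to the Euclidean value. The injectivity radius of $M$ is bounded below, so $(M,g,q_k)$ subconverges smoothly to an $O(2)$-symmetric steady gradient soliton. Its orbit space is a flat half-space. There $\varphi$ is bounded and concave, so it depends only on $\rho$. By Step 1 it tends to $1$ as $\rho\to\infty$.

The limit is therefore the product of $\R^{n-2}$ with a non-flat steady soliton surface. This is the cigar $d\rho^2+\tanh^2\!\rho\,d\theta^2$, on which the integral of $\Ric$ along a ray from the tip is $\int_0^\infty2\cosh^{-2}\!\rho\,d\rho=2$. Together with \eqref{e:quad}, this shows that for $s\ge L$,
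\[
\ip{\nabla f}{\gamma_k'(s)}=\int_0^s\Ric(\gamma_k',\gamma_k')=2+O(L^{-1})+o(1)\qquad(k\to\infty).
\]
Integrating in $s$ and passing to the limit gives $f_\infty(x)-f_\infty(q)=2|x-q|$. That is, $\ip{V}{\nu}=2$.

The points $q$ of this kind are dense in $\partial X$. So $X=\CC_\Sigma$, where $\Sigma$ is the closure of the set of these normals $\nu$. Finally, $X$ contains no line, since otherwise $M$ would split.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:nonuniq}]
Let $\nu_1,\nu_2,\dots$ be distinct points that are dense in $\Sigma$, with $\nu_1,\dots,\nu_m$ linearly independent. There are more than $m$ of them. Let $a_i=0$ for $i\le m$ and $a_i=i$ for $i>m$, and set
\[
H(x)=\inf_i\big(\ip{\nu_i}{x}+a_i\big),\qquad Y=\{H\ge0\},\qquad \mu_k=\sum_ie^{-\beta ka_i}\delta_{\nu_i}.
\]
Let $(M_k,g_k)$ be the soliton given by Proposition \ref{p:soliton} for $\mu_k$. Each of them is a flying wing asymptotic to $\CC_\Sigma$. We have $k^{-1}A_{\mu_k}(kx)=H(x)$ and $k^{-1}F_{\mu_k}(kx)\to H(x)$. So by Lemma \ref{l:GH}, $(M_k,k^{-2}g_k)$ converges to $Y$ for suitable base points.

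The set $Y$ has dimension $n-1$ and contains no line. We claim that it is not isometric to $\CC_\Sigma$. Near $0$ it coincides with the simplicial cone $\CC'$ defined by $\nu_1,\dots,\nu_m$. If $Y$ were a cone, its apex would be the extreme point $0$. Then $Y$ would equal both $\CC'$ and its own recession cone $\CC_\Sigma$. But $\CC'\ne\CC_\Sigma$, because $\nu_{m+1}\in S_V$ is not a non-negative combination of other points of $S_V$. This proves the claim.

Now suppose that infinitely many $M_k$ are isometric, up to scaling, to a single soliton $(M,g)$. Then $Y$ is the limit of $(M,\lambda_k^{-2}g,p_k)$ for some $\lambda_k>0$ and $p_k\in M$. Fix $p\in M$ and pass to a subsequence. There are three possibilities.
\begin{enumerate}
\item Both $d(p,p_k)$ and $\lambda_k$ are bounded. Then the limit has dimension $n$.
\item $\lambda_k\to\infty$ and $d(p,p_k)/\lambda_k$ is bounded. Then the limit is $\CC_\Sigma$.
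\item Both $d(p,p_k)$ and $d(p,p_k)/\lambda_k$ tend to infinity. Then the limit contains a line, by Toponogov's theorem.
\end{enumerate}
Each of these is a contradiction. So the $M_k$ represent infinitely many solitons up to isometry and scaling.
\end{proof}

\end{document}
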